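\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\MinCSP}{\textsc{MinCSP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\Low}{Low}
\DeclareMathOperator{\High}{High}

\title{A Dichotomy for FPT-Approximability of MinCSP\\ over Finite Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

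\begin{document}
\maketitle

\begin{abstract}
We determine for which finite constraint languages $\Gamma$ over a finite domain the problem $\MinCSP(\Gamma)$ can be FPT-approximated within a ratio that depends only on the optimum. In $\MinCSP(\Gamma)$, the goal is to delete as few constraints as possible so that the rest are satisfiable. A classification was previously known for the Boolean domain and for special families such as modular linear equations. We prove the following.
\begin{itemize}
\item \textbf{Algorithm}: if the core of $\Gamma$ has a near-unanimity polymorphism, then an assignment violating $\opt^{O(1)}$ constraints can be found in polynomial time.
\item \textbf{Matching lower bound}: otherwise, for every computable function $g$, no FPT algorithm distinguishes $\opt\le k$ from $\opt>g(k)$, unless \textsc{Clique} has a randomized FPT algorithm.
\end{itemize}
The same condition characterizes, with no complexity assumption, the languages whose unsatisfiable subinstances have the fractional Erd\H{o}s--P\'osa property.

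Our main contribution is a way of rounding the covering LP of $\MinCSP(\Gamma)$ with a loss that is independent of the size of the instance. It extends region growing from paths in digraphs to arbitrary refutations. We do not settle whether near-unanimity always gives a constant ratio in FPT time.
\end{abstract}

\section{Introduction}

Many deletion problems ask how far a set of constraints is from being satisfiable. For a finite set $\Gamma$ of relations over a finite domain, the problem $\MinCSP(\Gamma)$ takes a set $I$ of constraints over $\Gamma$ and asks for the least number $\opt(I)$ of constraints that an assignment can violate. Examples include minimum cuts, \textsc{Edge Bipartization}, \textsc{Almost 2-SAT} and \textsc{Nearest Codeword}. These problems are usually NP-hard, and they are often W[1]-hard when parameterized by the optimum. This has led to the study of their parameterized approximability. In its general form~\cite{Marx}, the question is whether an FPT algorithm can distinguish $\opt(I)\le k$ from $\opt(I)>g(k)$ for some computable function $g$. If so, we call the problem \emph{FPT-approximable}. Constant-factor approximation is the case of linear $g$.

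The closest earlier results are as follows.
\begin{enumerate}
\item On the Boolean domain, Bonnet et al.~\cite{BELM} classified constant-factor FPT-approximability, and Kim et al.~\cite{KKPW} classified exact fixed-parameter tractability.
\item Dabrowski et al.~\cite{DJOOW24,DJOOW26} studied linear equations over finite rings and found the optimal ratio for every ring $\ZZ_m$. They propose the classification of all finite-domain languages as a long-term goal, and note that only isolated cases are understood.
\item For languages with equality and constants, Dalmau et al.~\cite{DKM} proved that a polynomial-time constant-factor approximation requires a \emph{near-unanimity polymorphism}, unless $\mathrm{P}=\mathrm{NP}$. This is an operation that preserves $\Gamma$ and returns $s$ whenever all but one of its arguments equal $s$.
\item With such a polymorphism, one can satisfy all but $O(|I|^{1-\delta}\opt(I)^{\delta})$ constraints in randomized polynomial time, for some $\delta>0$~\cite{DKKMMO}. This bound grows with $|I|$, so it does not give an FPT-approximation.
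\end{enumerate}

\noindent We classify FPT-approximability for all finite domains.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a finite constraint language over a finite domain.
\begin{enumerate}
\item If the core of $\Gamma$ has a near-unanimity polymorphism, then there are a constant $\gamma$ and a deterministic polynomial-time algorithm that finds an assignment violating at most $\gamma\cdot\opt(I)^{\gamma}$ constraints of a given instance $I$.
\item Otherwise, $\MinCSP(\Gamma)$ is not FPT-approximable unless \textsc{Clique} has a randomized FPT algorithm. It has no constant-factor FPT-approximation unless $\mathrm{FPT}=\mathrm{W}[1]$.
\end{enumerate}
\end{theorem}

Thus, whenever FPT time gives any bound in terms of the optimum, polynomial time already gives a polynomial bound. The second part also confines the search for exact and constant-factor FPT algorithms to near-unanimity languages. Those two finer classifications remain open. The constant $\gamma$ depends on $\Gamma$ and is large.

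The dichotomy has a combinatorial counterpart. An \emph{obstruction} is an unsatisfiable subset of $I$. Let $\nu^*(I)$ be the maximum value of a fractional packing of obstructions in which every constraint has capacity one. Clearly, $\nu^*(I)\le\opt(I)$.

\begin{theorem}\label{thm:ep}
If the core of $\Gamma$ has a near-unanimity polymorphism, then $\opt(I)$ is bounded by a polynomial in $\nu^*(I)$. Otherwise, it is not bounded by any function of $\nu^*(I)$.
\end{theorem}

\paragraph*{Technical overview.}
By LP duality, $\nu^*(I)$ is the least total length that can be put on the constraints so that every obstruction has length at least one. Both positive results come from the following rounding theorem.

\begin{theorem}\label{thm:round}
Suppose that $\Gamma$ has a near-unanimity polymorphism. There is an algorithm that takes an instance $I$ and lengths $x\colon I\to\mathbb{Q}_{\ge0}$ of total $x(I)$, runs in time polynomial in the input size and $x(I)$, and returns either an obstruction of length at most $1$, or a set $Z$ of at most $(x(I)+2)^{O(1)}$ constraints such that $I-Z$ is satisfiable.
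\end{theorem}

Barto et al.~\cite{BKW} showed that every unsatisfiable instance of such a language has a refutation of bounded pathwidth. We read a refutation as a word over a finite semigroup of relations. By Simon's factorization forest theorem~\cite{Simon}, it is built in a bounded number of steps from \emph{chains} of gadgets that all define the same idempotent relation. We cut all long chains, one level at a time.

\subsection{Frames and Local Cuts}

Consider the domain $\{\bot,1,3,\top\}$ with all constants and two binary relations. The first forbids only the pair $(\top,\bot)$. The second is the graph of the permutation that swaps $1$ and $3$. This language has a near-unanimity polymorphism. A path of constraints of the first kind from $\top$ to $\bot$ must use $1$ or $3$ somewhere. Doing so may be expensive, since the component of the second relation at that place must be made bipartite. So a chain is cut by choosing a position and then solving a new deletion problem near that position. The LP may spread its weight thinly over all positions, and gadgets at different positions may share constraints.

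In Section~\ref{sec:frames} we show that every chain has two distinguished solutions, which play the roles of $\top$ and $\bot$, and an operation for splicing solutions together. We call this a \emph{frame}. Given a threshold $\theta$ on a distance function, the frame lets us assign a bounded number of intervals, called \emph{windows}, to each constraint. Whenever $\theta$ lies in one of the windows, we divide the length of the constraint by the width of that window. This preserves the total length up to a constant factor on average. The key lemma says that every contradiction between the two sides of $\theta$ is long in the new lengths.

\subsection{Algorithm for Near-Unanimity Languages}

The key lemma does not yet give a single gadget that is long in the new lengths, because the contradiction may be spread over many gadgets close to $\theta$. In Section~\ref{sec:algo} we show that the gadgets then either shrink quickly, or take part in the contradiction only through strictly weaker relations. The latter are handled by induction. Finally, we bound the number of distance functions that are needed. For this we adapt the pair-charging argument from Gupta's algorithm for \textsc{Directed Multicut}~\cite{Gupta}.

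\subsection{Hardness of FPT Approximation}

By a theorem of Barto~\cite{Barto}, a core without a near-unanimity polymorphism is not congruence distributive. We deduce that it can express either long disjunctions, by gadgets of linear size, or linear equations over a prime field. In the first case we reduce from \textsc{Dominating Set}~\cite{KLM}. In the second case we need hardness of \textsc{Nearest Codeword} for every computable ratio. We obtain it by using a random threshold graph in the reductions of Lin~\cite{Lin} and Bhattacharyya et al.~\cite{EvenSet}.

\bigskip\noindent\textbf{Roadmap.}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:frames} develops frames and local cuts. The positive parts of Theorems~\ref{thm:main} and~\ref{thm:ep} are proved in Section~\ref{sec:algo}, and the negative parts in Section~\ref{sec:hard}. Section~\ref{sec:concl} lists open problems.

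\section{Preliminaries}\label{sec:prelim}

\paragraph*{Constraints.}
A \emph{language} $\Gamma$ is a finite set of relations over a finite set $A$. A \emph{constraint} applies a relation of $\Gamma$ to a tuple of variables, its \emph{scope}. An \emph{instance} is a set of variables with a multiset of constraints. We identify an instance with its constraints, and a subset $Y\subseteq I$ keeps all variables of $I$. A \emph{solution} of $Y$ is an assignment that satisfies every constraint of $Y$. \emph{Lengths} are nonnegative rational weights $x$ on the constraints, and $x(Y)=\sum_{C\in Y}x(C)$. All implicit constants may depend on $\Gamma$.

\paragraph*{Polymorphisms.}
A \emph{polymorphism} of $\Gamma$ is an operation on $A$ that preserves every relation of $\Gamma$ when applied coordinatewise. The language is a \emph{core} if all its unary polymorphisms are permutations. Restricting $\Gamma$ to a smallest image of a unary polymorphism gives \emph{the core of} $\Gamma$. This does not change which sets of constraints are satisfiable, so we may assume that $\Gamma$ is a core. See~\cite{Survey} for background.

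In Sections~\ref{sec:frames} and~\ref{sec:algo}, $f$ is a near-unanimity polymorphism of $\Gamma$ of arity $d+1\ge3$. Satisfiability is then decidable in polynomial time by local consistency~\cite{FV}. This remains true if every variable has its own domain and near-unanimity operation, and if some variables are fixed to given values. We also use the following standard fact.

\begin{lemma}\label{lem:helly}
Suppose that no solution of $Y$ meets all demands in a family of demands of the form $v=s$, where $v$ is a variable and $s\in A$. Then the same holds for a subfamily of size at most $d$.
\end{lemma}
\begin{proof}
If a minimal such family had more than $d$ members, we could apply $f$ to $d+1$ solutions, each of which misses a different single demand.
\end{proof}

\paragraph*{Gadgets and words.}
A \emph{homomorphism} $\pi\colon N\to I$ maps variables to variables and constraints to constraints, respecting relations and scopes. We then say that $N$ is \emph{over} $I$. For lengths $x$ on $I$ we put $x(N)=x(\pi N)$, so that every constraint of $I$ is counted at most once.

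A \emph{gadget} of width $w$ over $I$ is an instance over $I$ with two $w$-tuples of variables, its \emph{tail} and \emph{head}. Its \emph{type} is the binary relation on $A^w$ formed by the values of its solutions on the tail and the head. If the head of $G$ and the tail of $H$ have the same image in $I$, then the \emph{concatenation} $GH$ is obtained from their disjoint union by identifying these two tuples. Its type is the composition of the two types. The tails and heads of the factors of a concatenation are its \emph{junctions}.

A \emph{word} of width $w$ is a nonempty sequence of binary relations on $A^w$, and its \emph{product} is their composition. A relation $P$ is \emph{idempotent} if $P\circ P=P$.

Barto et al.\ proved that, for a language with a near-unanimity polymorphism, there is an unsatisfiable instance of bounded pathwidth over every unsatisfiable instance. Listing the bags of a path decomposition as tuples gives the following form of their theorem.

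\begin{theorem}[\cite{BKW}]\label{thm:bkw}
If $\Gamma$ has a near-unanimity polymorphism, then there is a constant $w$ with the following property. Over every unsatisfiable instance there is a concatenation of width $w$ and empty type in which each gadget has at most one constraint and no variables outside its tail and head.
\end{theorem}

\begin{theorem}[\cite{Simon,Kuf}]\label{thm:simon}
For every finite semigroup there is a constant $h$ such that every word over it has a factorization tree of the following kind. The height is at most $h$, the leaves are the letters, and every inner node is the concatenation of its children. If a node has three or more children, then they all have the same idempotent product.
\end{theorem}

\section{Frames and Local Cuts}\label{sec:frames}

\subsection{Frames}

Let $N$ be an instance. We work with families of operations on $A$, one for each variable, which act on assignments coordinatewise. A family \emph{preserves} $N$ if, for every $C\in N$, it maps assignments satisfying $C$ to an assignment satisfying $C$.

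\begin{definition}
A \emph{preframe} on $N$ is a pair of preserving families $(\sigma,e)$ such that $\sigma_v\colon A\to A$ is a retraction onto a set $A_v$, $e_v$ maps $A^3$ to $A_v$, and
\[ e_v(s,t,s)=s\qquad\text{for all } s,t\in A_v. \]
A solution is \emph{reduced} if $\sigma$ fixes it, and $\Red(Y)$ is the set of reduced solutions of $Y\subseteq N$. A \emph{frame} $(\sigma,e,a,c)$ is a preframe together with $a,c\in\Red(N)$ such that
\[ e_v(a_v,t,c_v)=t\qquad\text{for all } t\in A_v. \]
The \emph{label} of $v$ is $(\sigma_v,e_v,a_v,c_v)$.
\end{definition}

There are $O(1)$ possible labels. An instance over a framed instance inherits the frame. We omit the subscript $v$ when it is clear. The next two lemmas use the method of minimal sets from tame congruence theory~\cite{HM}.

\begin{lemma}[Collapsing]\label{lem:collapse}
Let $(\sigma,e)$ be a preframe on $N$, and let $\cA,\cC\subseteq\Red(N)$ be nonempty sets with
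\[ e(\cA,\cA,\cC)\cup e(\cA,\cA\cup\cC,\cA)\subseteq\cA,\qquad e(\cA,\cC,\cC)\cup e(\cC,\cA\cup\cC,\cC)\subseteq\cC. \]
There is a family $\tau$ of retractions of the sets $A_v$, built from $e$ and constants in $\cA\cup\cC$, such that $\tau(\cA)=\{a'\}\subseteq\cA$ and $\tau(\cC)=\{c'\}\subseteq\cC$. Moreover, $(\tau\sigma,e',a',c')$ is a frame, where $e'(r,\cdot,t)$ is the $|A|!$-th iterate of $\tau e(r,\cdot,t)$.
\end{lemma}
\begin{proof}
Let $M$ be the monoid of unary families that are built from $e$ and constants in $\cA\cup\cC$ and that map $\cA$ into $\cA$ and $\cC$ into $\cC$. Choose $\tau\in M$ minimizing $\sum_v|\tau_v(A_v)|$, and replace it by a power that is a retraction. By minimality, $\tau\mu$ permutes every set $\tau_v(A_v)$ whenever $\mu\in M$.

For $r\in\cA$ and $t\in\cC$ we have $e(r,\cdot,t)\in M$, so $e'(r,\cdot,t)$ is the identity on the image of $\tau$. Pick $a'\in\tau(\cA)$ and $c'\in\tau(\cC)$. The map $e'(\cdot,a',c')$ belongs to $M$, so it is injective on the image of $\tau$. It sends all of $\tau(\cA)$ to $a'$, hence $\tau(\cA)=\{a'\}$. The map $e'(a',c',\cdot)$ shows in the same way that $\tau(\cC)=\{c'\}$. Finally, $e'(s,t,s)=s$ on the image of $\tau$.
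\end{proof}

Let $P$ be an idempotent relation on $A^w$ that is preserved by $f$. A \emph{loop} is a tuple $l$ with $(l,l)\in P$, and $L$ is the set of loops. A pair of loops is \emph{bad} if it is not in $P$. By the pigeonhole principle, for every $(s,t)\in P$ there is a loop $l$ with $(s,l),(l,t)\in P$. A \emph{polynomial} is an operation on $A^w$ built from $f$ and constants in $L$, and a \emph{term} is one built from $f$ alone. Polynomials preserve $P$ and $L$.

\begin{lemma}\label{lem:two}
For every bad pair $(l,l')$ there are a bad pair $(a,c)$, unary polynomials $\mu,\rho$ and a ternary term $e$ such that
\begin{enumerate}
\item $\mu(l)=a$ and $\mu(l')=c$;
\item $\rho(L)=\{a,c\}$, and $\rho$ fixes $a$ and $c$;
\item $e(a,a,c)=a$, $e(a,c,c)=c$, and $e(s,t,s)=s$ for all $s,t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Say that a pair \emph{reaches} its images under unary polynomials. Among the bad pairs reached by $(l,l')$, choose a class $\mathcal K$ of mutually reachable pairs that reaches no other bad pair. Every member of $\mathcal K$ satisfies the first item.

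Call a ternary term $g$ \emph{admissible} if it satisfies $g(s,t,s)=s$, and let it send a pair $(s,t)$ to $(g(s,s,t),g(s,t,t))$. Acting first by $g$ and then by $g'$ is the same as acting by the admissible term $g'(g(r,r,t),g(r,s,t),g(r,t,t))$. The terms $f(r,\dots,r,s,t,\dots,t)$, with $s$ in any one position, are admissible. The images of a pair under these terms form a walk from its first entry to its second. Since $P$ is transitive, one of the images of a bad pair is bad. Hence every member of $\mathcal K$ is sent to a member of $\mathcal K$ by some admissible term. As $\mathcal K$ is finite, some $(a,c)\in\mathcal K$ is fixed by an admissible term $e$. This gives the third item.

Choose a polynomial $\rho$ that fixes $a$ and $c$ and has $U=\rho(L)$ as small as possible. We may assume that it is a retraction on $L$. Every polynomial that sends $(a,c)$ to a bad pair is injective on $U$, since it can be followed by one that returns this pair to $(a,c)$. Let $E(r,\cdot,t)$ be the $|L|!$-th iterate of $\rho e(r,\cdot,t)$. On $U$ we have
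\[ E(r,s,r)=r,\qquad E(a,s,c)=s,\qquad E(r,E(r,s,t),t)=E(r,s,t). \]
Suppose that $s\in U\setminus\{a,c\}$. The map $E(\cdot,a,c)$ fixes $a$ and $c$, so it is injective on $U$. If $E(r,s,c)=a$ for some $r\in U$, then $E(r,a,c)=a$, which gives $r=a$ and $s=a$. Thus $E(\cdot,s,c)$ maps $U$ into $U\setminus\{a\}$ and is not injective. It sends $(a,c)$ to $(s,c)$, so $(s,c)\in P$. Symmetrically, $E(a,s,\cdot)$ shows that $(a,s)\in P$. By transitivity $(a,c)\in P$, a contradiction.
\end{proof}

Fix a label $\lambda=(\sigma,e,a,c)$ with $a\ne c$. A value $s\in\sigma(A)$ is \emph{tame} if $e(a,a,s)=a$ and $e(s,c,c)=c$. A relation $R\subseteq A^2$ is a \emph{link relation} for $\lambda$ if its two projections are equal and, for all $(s,t)\in R$,
\[ \sigma(s)\text{ and }\sigma(t)\text{ are tame},\qquad\text{and}\qquad \sigma(s)=c\ \text{ or }\ \sigma(t)=a. \]
A tuple is \emph{interior} if it lies in both projections of $P$. Let $P^\circ$ be the restriction of $P$ to interior tuples. It is idempotent, and its two projections are equal. For a coordinate $q$, put $P^\circ_q=\{(s_q,t_q):(s,t)\in P^\circ\}$.

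\begin{lemma}\label{lem:framing}
Let $N$ be a concatenation of gadgets of type $P$, and let $(l,l')$ be a bad pair. There are a frame on $N$, a preserving unary family $\mu$, a coordinate $q$ and a label $\lambda$ such that $P^\circ_q$ is a link relation for $\lambda$, and the $q$-th variable $v$ of every junction has label $\lambda$ and satisfies $\mu_v(l_q)=a_v$ and $\mu_v(l'_q)=c_v$.
\end{lemma}
\begin{proof}
For every loop, fix a solution of $N$ that takes this value on all junctions. Substituting these solutions for the constants turns every polynomial into a preserving family. Apply Lemma~\ref{lem:two}, and let $\sigma$ be a power of the family $\rho$ that is a retraction. Then $(\sigma,\sigma e)$ is a preframe. Let $\cA$ be the set of reduced solutions that equal $a$ on all junctions, and define $\cC$ likewise for $c$. Lemma~\ref{lem:collapse} gives a frame whose two solutions equal $a$ and $c$ on the junctions. Its operations $\sigma',e'$ act on all junctions as the same polynomials, and $\sigma'(L)=\{a,c\}$.

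Let $s$ be interior and fixed by $\sigma'$. There are loops before and after $s$ in $P$, and applying $\sigma'$ shows that they can be chosen in $\{a,c\}$. If $(a,s)\in P$, then $(s,c)\notin P$, so $(s,a)\in P$. Then $s$ is a loop other than $c$, and so $s=a$. Symmetrically, $(s,c)\in P$ implies $s=c$. Hence, if $s\notin\{a,c\}$, then $(c,s),(s,a)\in P$. Applying $e'$ to $(a,a),(a,a),(c,s)$ gives $(a,e'(a,a,s))\in P$, so $e'(a,a,s)=a$. Symmetrically, $e'(s,c,c)=c$. Both equations also hold for $s\in\{a,c\}$.

Finally, let $(s,t)\in P^\circ$. Some loop lies between $s$ and $t$, and $\sigma'$ sends it to $a$ or $c$. Therefore $\sigma'(t)=a$ or $\sigma'(s)=c$. Any coordinate $q$ on which $a$ and $c$ differ has the required properties.
\end{proof}

\subsection{Potentials and Windows}\label{sec:windows}

For the rest of this section, $J$ is a framed instance with lengths $x$ that are multiples of $1/|J|$. A \emph{port} is a variable $u$ with $a_u\ne c_u$. A set $Y\subseteq J$ \emph{links} a port $u$ to a port $v$ if every $\varphi\in\Red(Y)$ has tame values at $u$ and $v$ and satisfies $\varphi(u)=c_u$ or $\varphi(v)=a_v$. If $Y$ links $u$ to $v$ and $Y'$ links $v$ to $v'$, then $Y\cup Y'$ links $u$ to $v'$.

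A \emph{potential} is a function $p$ from ports to multiples of $1/|J|$ such that $p(v)\le p(u)+x(Y)$ whenever $Y$ links $u$ to $v$. Fix a potential and define
\begin{align*}
\Low_t(Y)&=\{\varphi\in\Red(Y):\varphi(v)=a_v\text{ whenever $Y$ links some $u$ to $v$ with }p(u)<t\},\\
\High_t(Y)&=\{\varphi\in\Red(Y):\varphi(u)=c_u\text{ whenever $Y$ links $u$ to some $v$ with }p(v)>t\}.
\end{align*}
Both sets shrink when $Y$ grows. When $t$ grows, the first shrinks and the second grows.

\begin{lemma}\label{lem:sep}
If $t'\ge t+x(Y)$, then $\Low_t(Y)\cap\High_{t'}(Y)\ne\emptyset$.
\end{lemma}
\begin{proof}
Let $V_a$ and $V_c$ be the sets of variables that are required to equal $a$ and $c$, respectively. They have tame values in all reduced solutions of $Y$. If one of the sets is empty, then $c$ or $a$ is the desired solution.

Let $v\in V_a$ and $u'\in V_c$, with links from $u$ to $v$ and from $u'$ to $v'$ as in the definitions. Since $p(v')>p(u)+x(Y)$, the set $Y$ does not link $u$ to $v'$. So some $\varphi\in\Red(Y)$ has $\varphi(u)\ne c$ and $\varphi(v')\ne a$, and hence $\varphi(v)=a$ and $\varphi(u')=c$.

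On $V_a\cup V_c$, the solution $e(\varphi,\psi,c)$ equals $a$ where both $\varphi$ and $\psi$ do, and equals $c$ where at least one of them does. Thus, for each $v\in V_a$, some reduced solution equals $a$ at $v$ and $c$ on all of $V_c$. Dually, $e(a,\varphi,\psi)$ equals $c$ where both do, and $a$ where at least one does. We use it to combine these solutions over all $v\in V_a$.
\end{proof}

Put $K=2d\ge4$. A \emph{token} is a tuple $\xi=(C,E_a,E_c,E)$, where $C\in J$ and the other entries are sets of tuples of the same arity as $C$. Each constraint has $O(1)$ tokens. A set $Y\subseteq J$ is a \emph{low witness} for $\xi$ at $t$ if all members of $\Red(Y)$ map the scope of $C$ into $E$, and all members of $\Low_{t-Kx(Y)}(Y)$ map it into $E_a$. A \emph{high witness} is defined in the same way with $\High_{t+Kx(Y)}(Y)$ and $E_c$. Let
\[ t^+(\xi)=\inf\{t:\xi\text{ has a low witness at }t\},\qquad t^-(\xi)=\sup\{t:\xi\text{ has a high witness at }t\}. \]
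These numbers are infinite or multiples of $1/|J|$.

A \emph{threshold} is an odd multiple $\theta$ of $1/(2|J|)$. A token is \emph{low} if $t^+(\xi)<\theta$ and \emph{high} if $t^-(\xi)>\theta$. It then has a witness of that kind at $\theta$. Otherwise it is \emph{open}, which means that $\theta$ lies in its \emph{window} $(t^-(\xi),t^+(\xi))$. Define new lengths by
\[ x^\theta(C)=\sum_{\xi\text{ an open token of }C}\frac{x(C)}{t^+(\xi)-t^-(\xi)}, \]
where unbounded windows contribute zero. A window of width $r$ contains $r|J|$ thresholds. By averaging, between any two consecutive integers there is a threshold with
\begin{equation}\label{eq:avg}
x^\theta(J)=O(x(J)).
\end{equation}

\subsection{Conflicts}

Fix a threshold $\theta$. Let $\pi\colon N\to J$, and let $(\sigma,e,a,c)$ be any frame on $N$, not necessarily the inherited one. The sets $\Red(Y)$, $\Low_t(Y)$ and $\High_t(Y)$ for $Y\subseteq J$ always refer to the frame of $J$.

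\begin{definition}
A \emph{low pin} is a triple $(v,\Lambda,Y)$, where $v$ is a variable of $N$, $\Lambda\subseteq A_v$ and $Y\subseteq J$, such that
\begin{enumerate}
\item $\Lambda$ contains $a_v$ and $c_v$ and is closed under $e_v$ and $\sigma_vf$;
\item $\sigma_v(\varphi(\pi v))\in\Lambda$ for all $\varphi\in\Red(Y)$;
\item $e_v(a_v,a_v,s)=a_v$ for all $s\in\Lambda$, and $\sigma_v(\varphi(\pi v))=a_v$ for all $\varphi\in\Low_{\theta-Kx(Y)}(Y)$.
\end{enumerate}
It \emph{demands} $v=a_v$. A \emph{high pin} demands $v=c_v$. It satisfies the first two conditions, together with $e_v(s,c_v,c_v)=c_v$ for all $s\in\Lambda$ and $\sigma_v(\varphi(\pi v))=c_v$ for all $\varphi\in\High_{\theta+Kx(Y)}(Y)$.

A \emph{conflict} is a framed instance $N$ over $J$ with a set of pins such that no solution of $N$ meets all their demands.
\end{definition}

Collapsing turns low and high tokens into pins. For a set $\cS$ of assignments, let $\cS[C]$ be the set of their values on the scope of $C$.

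\begin{lemma}\label{lem:pins}
Let $\cS\subseteq\Red(N)$ be closed under $e$ and $\sigma f$, and let $\cA,\cC\subseteq\cS$ be nonempty sets with
\begin{equation}\label{eq:filter}
e(\cA,\cA,\cS)\cup e(\cA,\cS,\cA)\subseteq\cA,\qquad e(\cS,\cC,\cC)\cup e(\cC,\cS,\cC)\subseteq\cC.
\end{equation}
For $C\in N$, let $\xi_C=(\pi C,\sigma^{-1}\cA[C],\sigma^{-1}\cC[C],\sigma^{-1}\cS[C])$. The following statements, and their duals for high pins, hold for the frame given by Lemma~\ref{lem:collapse}.
\begin{enumerate}
\item Let $(v,\Lambda,Y)$ be a low pin of the old frame. If all of $\cA$ meets its demand and all of $\cC$ maps $v$ into $\Lambda$, then the new frame has a low pin with the same demand.
\item If $\xi_C$ is low, then the new frame has a low pin at every variable of $C$. Together, these pins demand a tuple in $\cA[C]$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first case $\tau_v(a_v)=a'_v=a_v$. All constants in $\tau_v$ lie in $\Lambda$, so $\tau_v(\Lambda)\subseteq\Lambda$. It follows that $\tau_v(\Lambda)$ contains $a'_v$ and $c'_v$ and is closed under $e'_v$ and $\tau_v\sigma_vf$. For $s\in\Lambda$ we have $\tau_ve_v(a_v,a_v,s)=a_v$, hence $e'_v(a_v,a_v,s)=a_v$. So $(v,\tau_v(\Lambda),Y)$ is a low pin.

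In the second case, let $Y$ be a low witness for $\xi_C$ at $\theta$, and let $\Lambda$ be the set of values of $\tau(\cS)$ at a variable $v$ of $C$. The set $\tau(\cS)\subseteq\cS$ is closed under $e'$ and $\tau\sigma f$. By~\eqref{eq:filter}, $\tau e(a',a',\varphi)=a'$ for all $\varphi\in\cS$. So $(v,\Lambda,Y)$ is a low pin, and it demands the value of $a'\in\cA$.
\end{proof}

We can now prove the key lemma. In particular, it implies that every conflict has $x^\theta$-length at least $1/(4K)$.

\begin{lemma}\label{lem:conflict}
From every conflict we can obtain, by deleting constraints and changing the frame and the pins, a conflict $N$ with at most $d$ pins such that $x(N)>0$ and
\[ x^\theta(C)\ge\frac{x(C)}{4K\,x(N)}\qquad\text{for all }C\in\pi N. \]
\end{lemma}
\begin{proof}
Let $N$ be a conflict, and discard pins until the set of pins is minimal. By Lemma~\ref{lem:helly}, at most $d$ pins $(v_i,\Lambda_i,Y_i)$ remain. Put $Y=\pi N\cup\bigcup_iY_i$. For $\varphi\in\Red(Y)$, the assignment $\varphi^*=\sigma(\varphi\circ\pi)$ is a reduced solution of $N$ that maps each $v_i$ into $\Lambda_i$. It meets all low demands if $\varphi\in\Low_\theta(Y)$, and all high demands if $\varphi\in\High_\theta(Y)$. By Lemma~\ref{lem:sep}, $x(Y)>0$.

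We claim that $Kx(Y_i)\le x(Y)$ for every $i$. Suppose not. By minimality, some $\psi\in\Red(N)$ meets all demands except the $i$-th. If the $i$-th pin is low, then Lemma~\ref{lem:sep} gives $\varphi\in\Low_{\theta-Kx(Y_i)}(Y)\cap\High_\theta(Y)$. Consider the solution $e(a,\psi,\varphi^*)$. At the $i$-th pin its value is $e(a,\psi,a)=a$. At any other low pin it is $e(a,a,\varphi^*)=a$, and at a high pin it is $e(a,c,c)=c$. So it meets all demands, a contradiction. If the $i$-th pin is high, we use $e(\varphi^*,\psi,c)$ with $\varphi\in\Low_\theta(Y)\cap\High_{\theta+Kx(Y_i)}(Y)$ instead.

The claim gives $x(Y)\le x(N)+d\,x(Y)/K$. Hence $0<x(Y)\le2x(N)$.

Let $\cS$ consist of the reduced solutions of $N$ that map each $v_i$ into $\Lambda_i$. Let $\cA$ and $\cC$ be its subsets that meet all low demands and all high demands, respectively. They contain $a$ and $c$, and~\eqref{eq:filter} follows from the definition of pins. Apply Lemma~\ref{lem:pins}. If some $\xi_C$ is low or high, then the new frame has pins with all the old demands, as well as pins that force $C$ to hold. We delete $C$ and repeat the argument with this smaller conflict.

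Otherwise every $\xi_C$ is open. The set $Y$ is a low witness for $\xi_C$ at $\theta+Kx(Y)$ and a high witness at $\theta-Kx(Y)$. So the window of $\xi_C$ has width at most $2Kx(Y)\le4Kx(N)$.
\end{proof}

\section{Algorithm for Near-Unanimity Languages}\label{sec:algo}

We first prove the existential content of Theorem~\ref{thm:round}. Section~\ref{sec:time} makes the proof algorithmic. Given lengths $x$ on $I$, we call other lengths \emph{small} if their total is at most $(x(I)+2)^{O(1)}$. Rounding $x$ up to multiples of $1/|I|$ adds at most one to its total, and we do this whenever needed.

\subsection{Compressible Sets of Words}

\begin{definition}\label{def:comp}
A set $\cW$ of words of a fixed width is \emph{compressible} if, for every instance $I$ with lengths $x$, there are small lengths $y$ on $I$ with the following property. Let $G=G_1\cdots G_m$ be a concatenation over $I$ whose sequence of types is in $\cW$ and which is \emph{$y$-short}, meaning that $y(G_i)\le1$ for all $i$. Then there is $Y\subseteq I$ with $x(Y)\le1$ such that the values of every solution of $Y$ on the images of the tail and head of $G$ form a pair in the type of $G$. We call $Y$ a \emph{certificate} for $G$.
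\end{definition}

Our goal is to show that the set of all words of a given width is compressible. The set of one-letter words is compressible with $y=x$. Compressibility passes to subsets and to finite unions. It also passes to concatenations $\cW\cW'$, by adding the lengths obtained for $2x$.

A certificate need not respect a frame on $G$, but this can be arranged by passing to a larger instance. A \emph{decoration} is a label together with a map $\mu\colon A\to A$ and a list of $|A|^{2w}$ values. The \emph{decorated cover} $I^*$ has a variable $(v,\delta)$ for every variable $v$ of $I$ and every decoration $\delta$. It has a copy of $C\in I$ for every way of decorating the variables of $C$ such that the labels form a frame on $\{C\}$, the maps preserve $\{C\}$, and each of the listed assignments satisfies $C$. Thus $I^*$ is a framed instance over $I$ with $O(1)$ copies of each constraint. We \emph{lift} lengths from $I$ by giving each copy the original length. We \emph{project} lengths from $I^*$ by summing over copies.

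\begin{lemma}\label{lem:replace}
If $\cW$ is compressible, then $y$ can be chosen so that the following also holds. Suppose that $G$ in Definition~\ref{def:comp} carries a frame and a preserving unary family. Then there is a gadget $G'$ over $I$ with $x(G')\le1$ and the same type as $G$, which also carries a frame and a preserving unary family. On the tail and head, the images in $I$, the labels and the unary maps are the same as in $G$.
\end{lemma}
\begin{proof}
Apply compressibility to $I^*$ with the lift of $x$, and add the projection of the resulting lengths to $y$. Choose a list of solutions of $G$ that realize all pairs in its type. With the frame and the unary family, this decorates $G$ and makes it a short concatenation over $I^*$. Let $G'$ be its certificate in $I^*$, with the images of the tail and head of $G$ as tail and head. The type of $G'$ is contained in that of $G$. The listed assignments are solutions of $I^*$, so the two types are equal.
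\end{proof}

\subsection{Cutting Chains}\label{sec:chains}

Let $R$ be a link relation for a label $\lambda$. Consider a word $Q_1\dots Q_m$ of width one. A \emph{double step} is a triple $i<j<l$ such that $(s_i,s_j),(s_j,s_l)\in R$ for every sequence $s_0,\dots,s_m$ that satisfies $(s_{h-1},s_h)\in Q_h$ for all $h$. Let $\cW_R$ be the set of words that have no double step and whose letters all contain $R$. Every factor of a word in $\cW_R$ is again in $\cW_R$.

\emph{Throughout this subsection we assume that $\cW_R$ is compressible.} Let $J$ be a framed instance with lengths $x$. An \emph{$R$-chain} is a concatenation $G_1\cdots G_m$ over $J$ of gadgets of type $R$ whose junctions $u_0,\dots,u_m$ have label $\lambda$ in the inherited frame. When speaking of links and potentials, we identify junctions and gadgets with their images in $J$.

We \emph{trim} an $R$-chain by replacing each $G_i$ with a minimal subset all of whose reduced solutions map $(u_{i-1},u_i)$ into $R$. After trimming, $G_i$ still links $u_{i-1}$ to $u_i$, and its type contains $R$. Let $\cS$ be the set of reduced solutions of the trimmed chain. Let $\cA$ and $\cC$ be its subsets with $u_0=a$ and with $u_m=c$, respectively. Members of $\cA$ equal $a$ on all junctions, and members of $\cC$ equal $c$ on all junctions. Condition~\eqref{eq:filter} holds by tameness, so Lemma~\ref{lem:pins} assigns a token $\xi_C$ to every constraint. These tokens are determined locally.

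\begin{lemma}\label{lem:local}
Let $C\in G_i$ in a trimmed chain. Then $\cS[C]=\Red(G_i)[C]$. The sets $\cA[C]$ and $\cC[C]$ arise in the same way from the members of $\Red(G_i)$ with $u_{i-1}=a$ and with $u_i=c$, respectively. Moreover, $\cA[C]\cap\cC[C]=\emptyset$.
\end{lemma}
\begin{proof}
We extend a reduced solution of $G_i$ to the right. If its value $s$ at $u_i$ is $a$ or $c$, we continue with the solution $a$ or $c$. Otherwise, since $R$ is a link relation, $G_{i+1}$ has a reduced solution with end values $(s,a)$. We use it and then continue with $a$. The extension to the left is symmetric. This proves the first two statements.

Suppose that $\varphi\in\cA$ and $\varphi'\in\cC$ agree on the scope of $C$. By minimality, some reduced solution $\psi$ of $G_i-C$ has end values outside $R$. Then $e(\varphi,\psi,\varphi')$ has the same end values as $\psi$. It satisfies $G_i-C$ and agrees with $\varphi$ on the scope of $C$. So it is a reduced solution of $G_i$, a contradiction.
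\end{proof}

\begin{lemma}\label{lem:cross}
For every potential $p$ and integer $n$, there are small lengths $y$ on $J$ such that no $y$-short $R$-chain has $p(u_0)\le n-1$ and $p(u_m)\ge n+2$.
\end{lemma}
\begin{proof}
Choose a threshold $\theta\in(n,n+1)$ satisfying~\eqref{eq:avg}, and put
\[ X=x^\theta(J),\qquad \eps=\frac{1}{160K(d+2)(KX+1)}. \]
Let $y'$ be given by Lemma~\ref{lem:replace} for $\cW_R$ and the lengths $x^\theta/\eps$. Put $y=Kx+x^\theta/\eps+y'$. Suppose that a chain as in the statement exists. Trim it and write $\ell_i=x(G_i)$. Then $\ell_i\le1/K$ and $x^\theta(G_i)\le\eps$.

\medskip\noindent\textbf{The initial conflict.}
Call a junction $u_h$ \emph{low} if some $Y\subseteq J$ links a port $u$ to $u_h$ with $p(u)<\theta-Kx(Y)$. It then carries a low pin, whose set $\Lambda$ consists of the values of $\Red(Y)$ at $u_h$. Dually, call $u_h$ \emph{high} if some $Y$ links it to a port $v$ with $p(v)>\theta+Kx(Y)$.

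Call an index $i$ \emph{low} if $u_i$ is low or $\xi_C$ is low for some $C\in G_i$. Call it \emph{high} if $u_{i-1}$ is high or $\xi_C$ is high for some $C\in G_i$. The index $1$ is low, the index $m$ is high, and $m\ge3$. Choose a low $i_0$ and a high $j_0\ge i_0+2$ with $j_0-i_0$ minimum. No index in $[i_0+2,j_0-2]$ is low or high.

Collapse $\cA$ and $\cC$. Lemma~\ref{lem:pins} gives pins in $G_{i_0}$ that demand $u_{i_0}=a$ or a tuple in some $\cA[C]$. By Lemma~\ref{lem:local}, every solution that meets these demands has $\sigma(u_{i_0})\ne c$, where $\sigma$ belongs to $\lambda$. Dually, there are pins in $G_{j_0}$ that force $\sigma(u_{j_0-1})\ne a$. The gadgets in between link $u_{i_0}$ to $u_{j_0-1}$. So $G_{i_0}\cdots G_{j_0}$ is a conflict.

Put $s=i_0+2$ and $t=j_0-3$. None of the junctions $u_s,\dots,u_t$ is low or high, and all tokens $\xi_C$ in $G_{s+1},\dots,G_t$ are open. We proceed in rounds that shrink the interval $[s,t]$. We maintain a conflict $N$ that consists of an \emph{active} part
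\[ H=H_{s+1}\cdots H_t,\qquad H_i\subseteq G_i, \]
and a \emph{finished} part $F$, which meets $H$ only in $u_s$ and $u_t$. The active part is empty if $t\le s$. Initially, $F$ consists of at most six gadgets of $x^\theta$-length at most $\eps$. Each round adds at most $2d+4$ such gadgets. Thus, as long as at most $6KX$ rounds have been completed,
\begin{equation}\label{eq:finished}
x^\theta(F)\le\bigl(6+6KX(2d+4)\bigr)\eps\le\frac1{8K}.
\end{equation}

\medskip\noindent\textbf{A round.}
Apply Lemma~\ref{lem:conflict} to $N$, and let $r=x(N)>0$ be the resulting length. By~\eqref{eq:finished} we have $x(F)\le4Kr\,x^\theta(F)\le r/2$. Hence
\begin{equation}\label{eq:active}
r\le2\sum_{s<i\le t}\ell_i.
\end{equation}
In particular, the active part is not empty.

Consider the double steps in the sequence of types of $H$. If there is none, put $s'=t'=t$. Otherwise, let $s'$ be the first index at which a double step ends. Let $t'$ be the last index at which a double step starts, or $s'$ if that is larger. The type sequences of $H_{s+1}\cdots H_{s'-1}$ and $H_{t'+2}\cdots H_t$ are empty or belong to $\cW_R$.

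The new active part is $H_{s'+1}\cdots H_{t'}$. We move the other gadgets to $F$ as follows. The gadgets $H_{s'}$ and $H_{t'+1}$, where present, are moved unchanged. So is one gadget containing $v$, for each pinned variable $v$ among them. The rest form at most $d+2$ intervals. Each interval is $y'$-short, has its type sequence in $\cW_R$, and has no pins except possibly at its ends. We replace it by the gadget from Lemma~\ref{lem:replace}, which has $x^\theta$-length at most $\eps$. Its type and its end labels are unchanged, so $N$ remains a conflict.

\medskip\noindent\textbf{The active part shrinks.}
Let $\ell=\sum_{s'<i\le t'}\ell_i$. We claim that $\ell\le r/8$. For $s'<i\le t'$, let $Y_i\subseteq J$ be the union of those $G_h$ with $|h-i|\le2$ and $s'<h\le t'$. If $i\le s'+2$ or $i\ge t'-1$, add the old active part $H$ to $Y_i$. Then
\[ \sum_i x(Y_i)\le5\ell+4r. \]
One double step of $H$ ends at $s'$ and one starts at $t'$. Therefore $Y_i$ links some $u_g$ to some $u_h$, and $u_h$ to $u_{i-1}$, with $g,h\in[s,t]$. Since $u_g$ is not high, $p(u_h)\le\theta+Kx(Y_i)$. By Lemma~\ref{lem:local}, $Y_i$ witnesses that $t^+(\xi_C)\le\theta+2Kx(Y_i)$ for every $C\in G_i$. Symmetrically, $t^-(\xi_C)\ge\theta-2Kx(Y_i)$. These tokens are open, so
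\[ \ell_i\le4Kx(Y_i)\,x^\theta(G_i)\le4K\eps\,x(Y_i)\le x(Y_i)/40. \]
Summing gives $\ell\le\ell/8+r/10$, which proves the claim.

\medskip\noindent\textbf{Counting rounds.}
Let $N_j\subseteq J$ be the image of the conflict just after Lemma~\ref{lem:conflict} is applied in round $j$, and let $r_j=x(N_j)$. By~\eqref{eq:active} and the claim, $r_{j+1}\le r_j/4$. So the constraints of $N_j$ that lie in no later set have $x$-length at least $2r_j/3$. By Lemma~\ref{lem:conflict}, their $x^\theta$-length is at least $1/(6K)$. These sets are disjoint for different $j$. We can carry out $\lfloor6KX\rfloor+1$ rounds, which contradicts $x^\theta(J)=X$.
\end{proof}

Next we show that a few potentials suffice to cut all long chains.

\begin{lemma}\label{lem:chains}
There are small lengths $y$ on $J$ such that, for every $y$-short $R$-chain, some $Y\subseteq J$ with $x(Y)\le12$ links $u_0$ to $u_m$.
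\end{lemma}
\begin{proof}
Let $\kappa(u,v)$ be the least length of a set that links $u$ to $v$. It satisfies the triangle inequality. Start with $y=Kx$, so that all gadgets of a $y$-short chain have $x$-length at most $1/4$. While there is a $y$-short $R$-chain with $\kappa(u_0,u_m)>12$, \emph{select} it. Define the potential $p=\min\{12,\kappa(u_0,\cdot)\}$, and add to $y$ the lengths from Lemma~\ref{lem:cross} for $p$ and $n=1,\dots,9$. From then on, $p$ increases by less than $4$ between any junction of a $y$-short chain and any later junction. It suffices to show that $O(x(J)^2)$ chains are selected.

Give each token of $C$ the weight $x(C)$. The total weight is $O(x(J))$. Trim a selected chain, and let $p$ be its potential. Let $i_1\ge1$ be the first index with $p(u_{i_1})\ge2$, and let $j_1$ be the last index with $p(u_{j_1})\le10$. The gadgets $G_3,\dots,G_{i_1}$ are \emph{early}, and $G_{j_1+1},\dots,G_{m-1}$ are \emph{late}. The potential increases by at most $1/4$ per gadget, so $j_1\ge i_1+2$. It increases by at least $1$ across each of the two groups, so the union of each group has length at least $1$. Hence the set $T$ of tokens $\xi_C$ in early gadgets and the set $T'$ of those in late gadgets each have weight at least $1$. We show that the sets $T\times T'$ of different selected chains are disjoint. This gives the required bound.

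Suppose that the same token occurs in a gadget $G_i$ of one trimmed chain and in a gadget $\bar G_h$ of another, with junctions $\bar u$. By Lemma~\ref{lem:local}, no reduced solution of the union of their images has both $u_{i-1}=a$ and $\bar u_h=c$. Therefore $G_{i-1}\cup G_i\cup\bar G_h\cup\bar G_{h+1}$ links $u_{i-2}$ to $\bar u_{h+1}$, and
\begin{equation}\label{eq:short}
\kappa(u_{i-2},\bar u_{h+1})\le1.
\end{equation}
Now let a pair of tokens occur in an early $G_i$ and a late $G_j$ of a selected chain with potential $p$. Let it also occur in an early $\bar G_h$ and a late $\bar G_l$ of a chain selected afterwards. Using~\eqref{eq:short} in both directions, we get
\[ p(\bar u_{h+1})\le p(u_{i-2})+1<3,\qquad p(\bar u_{l-2})\ge p(u_{j+1})-1>9. \]
Since $h+1\le l-2$, the potential $p$ increases by more than $4$ along the later chain, a contradiction.
\end{proof}

\subsection{Compressing All Words}

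An idempotent relation $P$ on $A^w$ is \emph{good} if the following holds. Whenever $\cW$ is a compressible set of words with product $P$, the set $\cW^+$ of all concatenations of its members is compressible.

\begin{lemma}\label{lem:good}
If $\cW_R$ is compressible for each of the relations $R=P^\circ_q$, then $P$ is good.
\end{lemma}
\begin{proof}
We may assume that $f$ preserves $P$, since otherwise no gadget has type $P$. Let $I$ have lengths $x$. Put $b=|A|^w+1$ and $M=2b+|A|^{2w}b^2$. For every $q$ and every label $\lambda$ for which $P^\circ_q$ is a link relation, apply Lemma~\ref{lem:chains} to $J=I^*$ with the lift of $12Mx$. Let $z$ be the sum of the projections of the resulting lengths. Let $y$ be given by Lemma~\ref{lem:replace} for $\cW$ and $Mx+3z$.

Consider $W_1\cdots W_m$, where each $W_i$ is a $y$-short concatenation with type sequence in $\cW$. Let $\mathbf u_0,\dots,\mathbf u_m$ be the images in $I$ of the tails and heads of the $W_i$. Each $W_i$ has a certificate of $x$-length at most $1/M$. If $m\le2b$, then their union suffices, so assume $m>2b$.

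Let $(l,l')$ be a bad pair, and apply Lemma~\ref{lem:framing} to $W_1\cdots W_m$. Replace each $W_i$ by the gadget $W'_i$ from Lemma~\ref{lem:replace}, so that $z(W'_i)\le1/3$. For $1<i<m$, let $G_i=W'_{i-1}W'_iW'_{i+1}$, with the $q$-th variables of the tail and head of $W'_i$ as its tail and head. It has type $P^\circ_q$. Its frame and unary family, with the solution $a$ repeated as the list, make it a gadget over $I^*$. So $G_2\cdots G_{m-1}$ is a $P^\circ_q$-chain that is short for the lengths from Lemma~\ref{lem:chains}.

Let $1\le i\le b$ and $m-b\le j<m$. Lemma~\ref{lem:chains} gives a subset of $I^*$ that links the $i$-th junction to the $j$-th. Its image in $I$ has $x$-length at most $1/M$. Every solution $\varphi$ of this image yields a reduced solution $(v,\delta)\mapsto\sigma_\delta(\mu_\delta(\varphi(v)))$ of the linking set. Hence $\varphi$ cannot have both $\varphi(\mathbf u_i)=l$ and $\varphi(\mathbf u_j)=l'$.

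Let $Y$ be the union of these images, over all $i$, $j$ and bad pairs, and of the certificates of the first $b$ and the last $b$ factors. Then $x(Y)\le1$. Let $\varphi$ be a solution of $Y$. Two of the tuples $\varphi(\mathbf u_1),\dots,\varphi(\mathbf u_b)$ coincide. By transitivity, some $\varphi(\mathbf u_i)$ with $1\le i\le b$ is a loop, and $(\varphi(\mathbf u_0),\varphi(\mathbf u_i))\in P$. Likewise, some $\varphi(\mathbf u_j)$ with $m-b\le j<m$ is a loop, and $(\varphi(\mathbf u_j),\varphi(\mathbf u_m))\in P$. The two loops do not form a bad pair. Hence $(\varphi(\mathbf u_0),\varphi(\mathbf u_m))\in P$.
\end{proof}

\begin{proposition}\label{prop:all}
For every fixed $w$, the set of all words of width $w$ is compressible.
\end{proposition}
\begin{proof}
For fixed $h$, consider the words that have a factorization tree of height at most $h$ in which every node either has at most three children, or has children with a common good idempotent product. By induction on $h$, these words form a compressible set. With Theorem~\ref{thm:simon}, this gives a criterion: a set of words is compressible if every idempotent that is the product of each of four consecutive factors of one of its words is good.

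The empty relation is good, since a certificate for the first factor is unsatisfiable. We show that every nonempty idempotent $P$ of width one is good, by downward induction on $|P^\circ|$. Put $R=P^\circ$. Suppose that four consecutive factors of a word in $\cW_R$ have the same idempotent product $Q$. All letters contain the idempotent $R$, so $Q\supseteq R$. The projections of $R$ are equal, so $Q^\circ\supseteq R$. If $Q^\circ=R$, then the two middle factors form a double step. Hence $|Q^\circ|>|P^\circ|$, and $Q$ is good by induction. By the criterion $\cW_R$ is compressible, and $P$ is good by Lemma~\ref{lem:good}.

It follows that the set of all words of width one is compressible. By Lemma~\ref{lem:good}, every idempotent of width $w$ is good, and the criterion applies once more.
\end{proof}

Take $w$ from Theorem~\ref{thm:bkw}, take $y$ from Proposition~\ref{prop:all}, and let $Z=\{C:y(C)>1\}$. Then $|Z|\le y(I)$. If $I-Z$ is unsatisfiable, then Theorem~\ref{thm:bkw} gives a $y$-short concatenation of empty type. Its certificate is an obstruction of length at most $1$. So one of the two outcomes of Theorem~\ref{thm:round} always exists.

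Applying this to twice an optimal solution of the covering LP proves the first part of Theorem~\ref{thm:ep}.

\subsection{Running Time}\label{sec:time}

The proof refers to optima over all subsets of an instance, such as $\kappa$ and $t^\pm$. We do not compute them. Instead, we keep the best sets seen so far and start again when a better one appears.

A \emph{compressor} for $\cW$ is an algorithm that receives $(I,x)$, announces small lengths $y$, and then answers queries. A query is a $y$-short concatenation with type sequence in $\cW$. The answer is either a certificate or a \emph{revision}, which is an announcement of new small lengths $y$. The number of revisions must be polynomial in $|I|$ and $x(I)$. The running time must be polynomial in these quantities and the total size of the queries. We use the same terms for the algorithmic versions of Lemmas~\ref{lem:replace}, \ref{lem:cross} and~\ref{lem:chains}. In the case of Lemma~\ref{lem:cross}, every query is a supposedly impossible chain and must be answered by a revision.

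\begin{lemma}\label{lem:effective}
For every fixed $w$, the set of all words of width $w$ has a compressor.
\end{lemma}
\begin{proof}
We follow the proofs above. Their nesting depth is bounded in terms of $\Gamma$ and $w$. Each construction uses polynomially many earlier ones, on instances of size $O(|I|)$ with small lengths. A revision by a subroutine causes a revision by its caller, and all subroutines whose input has changed are restarted. The dependencies have bounded depth, so the number of revisions stays polynomial.

Factorization trees are found by dynamic programming. Types, links, tokens, trimmed gadgets and minimal sets of pins are found by satisfiability tests. All sets of solutions in these tests are defined by constraints and by unary restrictions that are closed under the near-unanimity family $\sigma f$, so the tests take polynomial time. Lemma~\ref{lem:two} concerns objects of constant size. Three steps remain.

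\emph{Collapsing.} Store $\tau$ as a table, starting with the identity, and pick $a'\in\tau(\cA)$ and $c'\in\tau(\cC)$. Test whether $\tau(\cA)$ or $\tau(\cC)$ has a second element, and whether $e'(a',\cdot,c')$ is the identity on the image. If the conclusion of Lemma~\ref{lem:collapse} fails, then one of the maps in its proof is not injective on some $\tau_v(A_v)$. Composing with that map and passing to a retraction decreases $\sum_v|\tau_v(A_v)|$. This happens at most $|A|$ times per variable.

\emph{Optima.} In Lemma~\ref{lem:chains}, let $\kappa(u,v)$ be the length of the shortest linking set seen so far, and keep this table closed under the triangle inequality by taking unions. In Lemma~\ref{lem:cross}, let $t^+(\xi)$ and $t^-(\xi)$ be the values given by the best witnesses seen so far. Similarly, store for each port the best known links showing that it is low or high. The bound~\eqref{eq:avg} holds for any such tables, and every low or high object has a stored witness.

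The proofs use optimality only to say that a table entry is at least as good as the value given by some explicitly constructed set $Y$. A query involves polynomially many such sets, and we compare each of them with all entries. If an entry improves, then we update it, discard everything computed from that table, and make a revision. If none improves, then the proof goes through as written. In Lemma~\ref{lem:cross} the proof ends in a contradiction, so a revision must occur. Finite entries are multiples of $1/|J|$ of absolute value $O(x(J)+1)$. Hence each table improves only polynomially often between restarts.

\emph{Selecting chains.} In Lemma~\ref{lem:chains}, a query with $\kappa(u_0,u_m)\le12$ is answered from the table. Otherwise, if an existing potential increases by at least $4$ along the chain, we pass that part of the chain to Lemma~\ref{lem:cross} and obtain a revision. In the remaining case we select the chain, which is also a revision. The disjointness argument uses only that earlier potentials increase by less than $4$ along the new chain, together with the explicit linking sets in its proof. So $O(x(J)^2)$ chains are selected between two changes of $\kappa$.
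\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Run the compressor from Lemma~\ref{lem:effective}, and let $Z=\{C:y(C)>1\}$. If $I-Z$ is satisfiable, return $Z$. Otherwise, find a concatenation as in Theorem~\ref{thm:bkw} over $I-Z$. This is a reachability problem on pairs consisting of a $w$-tuple of variables and a subset of $A^w$. Submit the concatenation as a query. Return the certificate if there is one, and repeat after a revision.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:main}]
We use iterative reweighting, as in~\cite{BG}. If $I$ is satisfiable, we return a solution. Otherwise we try $k=1,2,\dots$ in turn. Give every constraint weight $1$, and apply Theorem~\ref{thm:round} to the weights scaled to total $4k$. If it returns a set $Z$, output a solution of $I-Z$. If it returns an obstruction, double the weights on it and repeat. Move to the next $k$ after more than $3k\ln|I|$ doublings.

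Suppose that $k\ge\opt(I)$. Every obstruction meets an optimal deletion set, so after $t$ doublings some constraint has weight at least $2^{t/k}$. The total weight is at most $|I|(1+1/(4k))^t$. Hence $t\le3k\ln|I|$. So the algorithm stops at some $k\le\opt(I)$, with $|Z|\le(4k+2)^{O(1)}$.
\end{proof}

\section{Hardness of FPT Approximation}\label{sec:hard}

Let $\Gamma$ be a core without a near-unanimity polymorphism. Let $\mathbf A$ be the algebra of its \emph{idempotent} polymorphisms, meaning those that satisfy $g(s,\dots,s)=s$. Let $\mathcal V$ be the variety generated by $\mathbf A$. Barto~\cite{Barto} proved that a finitely related finite algebra in a congruence distributive variety has a near-unanimity term. Hence $\mathcal V$ is not congruence distributive. After a general reduction, we consider two cases according to whether $\mathcal V$ is congruence modular.

\subsection{Simulating Crisp Constraints}

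Let $\mathbf B$ be a finite algebra in $\mathcal V$, and fix finitely many relations that are invariant under $\mathbf B$. A \emph{$\mathbf B$-system} $S$ consists of \emph{crisp} constraints over these relations, which cannot be deleted, and \emph{soft} constraints of the form $v=b$. Let $\opt(S)$ be the least number of soft constraints that must be deleted. Let $\nu^*(S)$ be the least total length on the soft constraints that gives every obstruction length at least one. Both are infinite if the crisp constraints are unsatisfiable.

\begin{lemma}\label{lem:sim}
Given a $\mathbf B$-system $S$ and an integer $h$, we can construct in time polynomial in $|S|$ and $h$ an instance $I$ over $\Gamma$ such that
\[ \min\{\opt(S),h+1\}\le\opt(I)\le O(\opt(S))\qquad\text{and}\qquad\nu^*(I)\le O(\nu^*(S)). \]
\end{lemma}
\begin{proof}
The algebra $\mathbf B$ is a homomorphic image of a subalgebra of some $\mathbf A^r$. Replace each variable by an $r$-tuple that is crisply restricted to this subalgebra. Replace each crisp relation by its preimage, and each soft constraint $v=b$ by $r$ soft constraints that fix a chosen preimage of $b$. So we may assume that $\mathbf B=\mathbf A$.

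Every nonempty invariant relation of $\mathbf A$ has a primitive positive definition from $\Gamma$, equality and constants~\cite{Survey}. Expand the crisp constraints accordingly. Add a variable $t_b$ for each $b\in A$, and a crisp \emph{template} constraint $Q(t_{b_1},\dots,t_{b_j})$ for every tuple $(b_1,\dots,b_j)$ of every $Q\in\Gamma$. Remove crisp equalities by identifying variables, and remove crisp constraints $v=b$ by identifying $v$ with $t_b$. Take $h+1$ copies of every remaining crisp constraint. For each soft constraint $v=b$, add one copy of the template constraints with $v$ in place of $t_b$.

An assignment to $S$ extends by $t_b=b$, and it then violates $O(1)$ constraints of $I$ for each violated soft constraint. This gives the upper bound on $\opt(I)$. It also gives the bound on $\nu^*(I)$, by copying the length of each soft constraint to the constraints that replace it.

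Conversely, an assignment that violates at most $h$ constraints of $I$ satisfies all crisp ones. Since $\Gamma$ is a core, its values on the variables $t_b$ form an automorphism. After applying the inverse, we may assume that $t_b=b$ for all $b$. If the copy for $v=b$ is satisfied, then it defines an automorphism that fixes all elements other than $b$. It therefore fixes $b$, and $v=b$ holds.
\end{proof}

\subsection{Hardness from Disjunctions}

Assume that $\mathcal V$ is not congruence modular. This condition has been a source of hardness before~\cite{BCV}. We use the following test of Dent et al.~\cite{DKS}. Let $\Sigma$ be a set of identities that makes all its operations idempotent. Its \emph{derivative} adds the statement that $t$ is independent of its $i$-th argument whenever $\Sigma$ implies an identity $t(z_1,\dots,z_j)=z$ in variables with $z_i\ne z$. If the derivative forces all elements to be equal, then every variety with terms satisfying $\Sigma$ is congruence modular.

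Let $\mathbf B$ be the free algebra in $\mathcal V$ on two generators, denoted $0$ and $1$. It is finite. Let $Q\le\mathbf B^3$ be generated by
\[ (0,0,0),\quad(0,1,1),\quad(1,0,1),\quad(1,1,1). \]
A \emph{clause} on $v_1,\dots,v_m$ consists of new variables $z_0,\dots,z_m$ and the crisp constraints $z_0=0$, $z_m=1$ and $Q(v_i,z_{i-1},z_i)$ for all $i$.

\begin{lemma}\label{lem:clause}
An assignment of values from $\{0,1\}$ to $v_1,\dots,v_m$ extends to a solution of the clause if and only if it is not all-zero.
\end{lemma}
\begin{proof}
If some $v_i$ equals $1$, let the $z$-variables switch from $0$ to $1$ at the first such $i$. Suppose that the all-zero assignment extends. Then there are terms $t_1,\dots,t_m$ with
\[ t_i(0,0,1,1)=0,\qquad t_i(0,1,0,1)=z_{i-1},\qquad t_i(0,1,1,1)=z_i. \]
Since $\mathbf B$ is free, these equations give identities of $\mathcal V$ after the inner $z_i$ are eliminated. By the first equation, the derivative makes $t_i$ independent of its third argument. Then $z_{i-1}=z_i$ for all $i$, so the two generators are equal. Thus $\mathcal V$ is congruence modular, a contradiction.
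\end{proof}

Given a family of sets, introduce a variable with a soft constraint $v=0$ for each element, and a clause for each set. By Lemma~\ref{lem:clause}, the feasible deletion sets are exactly the hitting sets. Karthik et al.~\cite{KLM} proved that \textsc{Dominating Set}, and hence \textsc{Hitting Set}, has no FPT-approximation within any computable function of $k$ unless $\mathrm{FPT}=\mathrm{W}[1]$. By Lemma~\ref{lem:sim}, the same holds for $\MinCSP(\Gamma)$.

The family of all $t$-subsets of a $2t$-element set gives $\opt(S)=t+1$ and $\nu^*(S)\le2$. This proves the negative parts of Theorems~\ref{thm:main} and~\ref{thm:ep} in this case.

\subsection{Hardness from Linear Equations}

Now assume that $\mathcal V$ is congruence modular. A modular lattice that is not distributive contains a diamond, so $\mathcal V$ is not congruence meet-semidistributive. It is known that $\mathbf A$ then has a subalgebra with a nontrivial quotient $\mathbf B$ of the following form~\cite{HM,Val}. The universe is a vector space over a prime field $\FF_p$, and every operation is a sum of linear maps applied to its arguments. Hence addition and all constants are invariant relations of $\mathbf B$.

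The \emph{weight} of a vector is its number of nonzero entries. Finding a minimum-weight solution of a linear system over $\FF_p$ is the \textsc{Nearest Codeword} problem. It can be written as a $\mathbf B$-system with soft constraints $v=0$, by splitting long equations and multiplying the right-hand sides by a fixed nonzero vector. A linear functional that sends this vector to $1$ turns solutions over $\mathbf B$ into solutions over $\FF_p$, so the feasible deletion sets are unchanged.

\textsc{Nearest Codeword} is W[1]-hard to approximate within any constant factor~\cite[Theorem~5.1]{EvenSet}. For arbitrary ratios we use the following variant of the reductions in~\cite{Lin,EvenSet}.

\begin{lemma}\label{lem:ncp}
Let $p$ be a prime and let $g$ be computable. Unless \textsc{Clique} has a randomized FPT algorithm, no FPT algorithm distinguishes linear systems over $\FF_p$ that have a solution of weight at most $k$ from those that have no solution of weight at most $g(k)$.
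\end{lemma}
\begin{proof}
Let $G$ be a graph on $n$ vertices, and suppose that we seek a clique of size $k\ge3$. Put $s=\binom k2$, $h=(k+1)^2$ and $D=\lceil n^{1/k}\rceil$. Take a set $B$ of $8hD^k$ new vertices. Join each of them to each vertex of $G$ independently with probability $1/D$. Let $q$ be the least power of $p$ with $q\ge n^2+|B|$, and identify the edges of $G$ and the members of $B$ with distinct elements of $\FF_q$.

Introduce an unknown $w_{\eta,z}\in\FF_q$ whenever $z\in B$ is joined to both ends of the edge $\eta$. Impose the equations
\[ \sum_\eta w_{\eta,z}\,\eta^j=0\quad(z\in B,\ 0\le j\le s-2),\qquad \sum_z w_{\eta,z}\,z^j=0\quad(\eta\in E(G),\ 0\le j\le h-2). \]

Suppose that $G$ has a $k$-clique. The number of its common neighbours in $B$ is binomial with mean $8h$. By Chebyshev's inequality, there are at least $h$ of them with probability at least $2/3$. Take a linear dependency $(\alpha_\eta)$ among the $s$ vectors $(\eta^j)_{j\le s-2}$ of the clique edges. Take a dependency $(\beta_z)$ among the vectors $(z^j)_{j\le h-2}$ of $h$ common neighbours. Then $w_{\eta,z}=\alpha_\eta\beta_z$ is a nonzero solution of weight at most $sh$.

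Suppose that $G$ has no $k$-clique, and consider a nonzero solution of weight at most $g(sh)$. Let $B'\subseteq B$ and $U\subseteq V(G)$ be the vertices that occur in its support. By the Vandermonde determinant, each $z\in B'$ occurs with at least $s$ edges, and these edges span at least $k+1$ vertices. Likewise, each vertex of $U$ has at least $h$ neighbours in $B'$. So the number of edges between $U$ and $B'$ is at least
\[ \max\{(k+1)|B'|,\ h|U|\}\ \ge\ k|B'|+(k+1)|U|. \]
For given sizes, the expected number of such pairs $(U,B')$ is at most
\[ n^{|U|}\,(8hD^k)^{|B'|}\,2^{|U||B'|}\,D^{-k|B'|-(k+1)|U|}\ \le\ (8h)^{|B'|}\,2^{|U||B'|}/D. \]
Both sizes are at most $2g(sh)$. By first padding $G$ with isolated vertices, whose number is a computable function of $k$, we make the total probability less than $1/3$.

For each unknown in turn, add the equation that sets it to $1$. To pass to $\FF_p$, write $w_{\eta,z}=\sum_{\delta\in\FF_q\setminus\{0\}}\delta\,v_{\eta,z,\delta}$ with unknowns $v_{\eta,z,\delta}\in\FF_p$, and expand the equations in a basis of $\FF_q$. This preserves the minimum weight. We accept if the supposed algorithm accepts one of these systems with parameter $sh$.
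\end{proof}

With Lemma~\ref{lem:sim}, this completes the proof of Theorem~\ref{thm:main}.

For Theorem~\ref{thm:ep}, take unknowns $v_z$ for $z\in\{0,1\}^r$. For every multilinear monomial $M$ of degree at most two, impose an equation $\sum_zM(z)v_z=b_M$. There are at most $(p2^r)^t$ vectors of weight at most $t$, and at least $p^{\binom r2}$ choices of right-hand sides. So for every $t$ and all large $r$, some choice gives $\opt(S)>t$.

On the other hand, suppose that the system cannot be solved with $v_z=0$ for all $z$ in a set $U$. Then the monomials are linearly dependent outside $U$. A nonzero multilinear polynomial of degree at most two is nonzero on at least a quarter of $\{0,1\}^r$, so $|U|\ge2^{r-2}$. Hence $\nu^*(S)\le4$, and Lemma~\ref{lem:sim} completes the proof of Theorem~\ref{thm:ep}.

\section{Conclusion}\label{sec:concl}

We have shown that near-unanimity is the exact boundary of FPT-approximability for finite-domain $\MinCSP$, and that on the tractable side a polynomial bound is achieved in polynomial time. The same boundary governs the fractional Erd\H{o}s--P\'osa property.

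The main remaining question is whether every near-unanimity language has a constant-factor FPT-approximation. This is true on the Boolean domain~\cite{BELM}. By Theorem~\ref{thm:main}, a positive answer would complete the constant-factor classification proposed in~\cite{DJOOW26}. The covering LP alone cannot give it, since its integrality gap is unbounded already for \textsc{Edge Bipartization}. Our rescaling~\eqref{eq:avg} loses only a constant factor. The polynomial losses come from the number of rounds in Lemma~\ref{lem:cross} and the number of potentials in Lemma~\ref{lem:chains}. Can iterative compression remove them?

Two smaller questions also remain. Can the exponent in Theorem~\ref{thm:main} be made independent of $\Gamma$? Can Lemma~\ref{lem:ncp} be derandomized? The latter would base the whole dichotomy on $\mathrm{FPT}\ne\mathrm{W}[1]$.

\end{document}
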